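\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\Bmc}{\mathcal{B}}
\newcommand{\Cmc}{\mathcal{C}}
\newcommand{\Tmc}{\mathcal{T}}
\newcommand{\Zmc}{\mathcal{Z}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\MCG}{\mathrm{MCG}}

\begin{document}

\title[Cocompact extensions of convex $\rp^3$ structures]{Cocompact Extensions of Convex $\rp^3$ Structures and the Moduli Space of Convex $\rp^2$ Structures}
\author{Claude}
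\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every convex cocompact subgroup of $\PGL(4,\R)$ is a retract of a discrete group that acts cocompactly on a properly convex domain in $\rp^3$. In contrast with Brooks' theorem for Kleinian groups, the given group does not have to be perturbed. We also show that for every closed oriented surface $S$ of genus at least two, there is a single closed hyperbolizable $3$-manifold $M\supset S$ so that every point in the moduli space of convex $\rp^2$ structures on $S$ is induced by a strictly convex $\rp^3$ structure on $M$ in which $S$ is totally geodesic. An analogous statement holds for finite-area structures on punctured surfaces. Both results follow from an explicit procedure that turns an invariant convex polyhedron into a Coxeter polyhedron by three rounds of truncations.
\end{abstract}

\maketitle
\tableofcontents

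\section{Introduction}

Let $S$ be a connected, oriented surface of genus $g$ with $n$ punctures and $\chi(S)<0$. A \emph{convex $\rp^d$ structure} on a $d$-manifold identifies it with a quotient $\Omega/\Gamma$, where $\Omega\subset\rp^d$ is a properly convex domain and $\Gamma\subset\PGL(d+1,\R)$ is discrete. The structure is \emph{strictly convex} if $\partial\Omega$ contains no segment. A discrete group that acts cocompactly on $\Omega$ is said to \emph{divide} $\Omega$. We write $\Cmc(S)^{\rm fin}$ for the deformation space of convex $\rp^2$ structures of finite Hilbert area on $S$. When $S$ is closed, this is Goldman's cell of dimension $16g-16$ \cite{Go}. Its quotient by the mapping class group $\MCG(S)$ was augmented by Loftin \cite{Lo}, and Loftin--Zhang \cite{LZ} gave coordinates on the augmented space. So convex structures on surfaces are both plentiful and well understood. It is much less clear how plentiful they are on closed manifolds of higher dimension. In this article, we ask which convex surfaces, and which compact pieces of convex $3$-manifolds, can occur inside a closed convex $\rp^3$ manifold.

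For comparison, consider the same question in hyperbolic geometry. Brooks \cite{Br} proved that a convex cocompact Kleinian group lies in a cocompact one after an arbitrarily small deformation. Fujii--Soma \cite{FS} showed that the closed hyperbolic surfaces that embed totally geodesically in closed hyperbolic $3$-manifolds are dense in moduli space. Neither statement can be made exact. By Mostow rigidity, only countably many conjugacy classes of groups, and countably many surfaces, occur. A fixed $3$-manifold contains only finitely many such surfaces of a given genus.

In convex projective geometry all surfaces occur, and one $3$-manifold accounts for the whole moduli space.

\begin{thm}\label{thm: surface}
There is an orientable $3$-manifold $M$, with a proper embedding $S\subset M$, that has the following property. For every $\mu\in\Cmc(S)^{\rm fin}$, there is a convex $\rp^3$ structure of finite Hilbert volume on $M$ in which $S$ is totally geodesic, and which induces on $S$ a structure in the $\MCG(S)$-orbit of $\mu$.

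If $S$ is closed, then $M$ is closed and admits a hyperbolic metric, and all of these structures on $M$ are strictly convex.
\end{thm}

In particular, every hyperbolic surface of genus $g$ is totally geodesic in some strictly convex structure on one closed $3$-manifold. Also, the coordinates in \cite{LZ} show that the moduli space of a closed surface is dense in the augmented moduli space. Hence every point of the latter is a limit of totally geodesic surfaces in the fixed manifold $M$.

Our second theorem is an exact version of Brooks' theorem. It applies to all groups that are convex cocompact in the sense of Danciger--Gu\'eritaud--Kassel \cite{DGK} (see Definition \ref{def: cc}). These may be reducible, may have torsion, and need not be word hyperbolic.

\begin{thm}\label{thm: main}
Let $\Gamma\subset\PGL(4,\R)$ be a discrete group that acts convex cocompactly on a properly convex domain $\Omega\subset\rp^3$, and let $K\subset\Omega$ be compact. Then there is a properly convex domain $\Omega'$ with $K\subset\Omega'\subset\Omega$, and a group $W\subset\PGL(4,\R)$ generated by reflections and normalized by $\Gamma$, so that the following hold.
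\begin{enumerate}
\item The group $\Gamma'$ generated by $W$ and $\Gamma$ is $W\rtimes\Gamma$, and it divides $\Omega'$.
\item If $\Gamma$ is word hyperbolic, then $\Omega'$ is strictly convex.
\item If $\Gamma$ is torsion-free, then it lies in a torsion-free subgroup $\Gamma''\subset\Gamma'$ of index at most $32$. A neighborhood of the image of $K$ in $\Omega/\Gamma$ embeds projectively in the closed manifold $M=\Omega'/\Gamma''$.
\item In the setting of (3), every representation $\Gamma\to\PGL(4,\R)$ sufficiently close to the inclusion extends to the holonomy of a convex $\rp^3$ structure on $M$.
\end{enumerate}
\end{thm}

For example, every convex cocompact Kleinian group, whatever its traces, lies in a group that divides a strictly convex domain in $\rp^3$. More generally, we obtain the following characterization.

\begin{cor}\label{cor: Anosov}
An infinite subgroup of $\PGL(4,\R)$ is projective Anosov and preserves a properly convex domain if and only if it is a retract of a group that divides a strictly convex domain in $\rp^3$.
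\end{cor}

Closed convex $\rp^3$ manifolds have previously been obtained by bending \cite{JM}, by other deformations of hyperbolic structures \cite{CLT}, from reflection groups \cite{Be4,Ch,CL}, and by gluing along totally geodesic tori \cite{BDL,BV}. To our knowledge, none of these constructions allows an arbitrary convex cocompact subgroup to be prescribed. The combination theorems in \cite{DGK2} do enlarge given groups, by forming free products and amalgams. Canary--Tsouvalas \cite{CT} proved that a torsion-free projective Anosov subgroup of $\SL(4,\R)$ is isomorphic to a convex cocompact Kleinian group. With Brooks' theorem, this places it in a closed $3$-manifold group, but only as an abstract group.

Like Brooks, we close up the ends of a manifold by covering them with mirrors. Topologically, this is the reflection group trick of Davis \cite{Da}, and convexity comes from Vinberg's theory \cite{Vi}. The difficulty is that two adjacent mirrors must satisfy an exact equation. The new ingredient is Theorem \ref{thm: mirrors}, which solves all of these equations starting from a simple polyhedron of any shape. We truncate its vertices, then its edges, and then its vertices again. In the first round, each new reflection is found from earlier ones by linear algebra, as for Choi's orderable polyhedra \cite{Ch}. The last round is the usual truncation of hyperideal vertices, which Marquis \cite{Ma17} carried out for projective Coxeter polytopes. The essential round is the second one. There each new face has four neighbors, which is one too many for linear algebra, and we meet the extra equation by adjusting the depth of the cut. The combinatorics of the output depends only on the combinatorics of the input, and this is why one manifold suffices in Theorem \ref{thm: surface}.

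The paper is organized as follows. Section \ref{sec: poly} introduces invariant polyhedra and their truncations, and states the version of Vinberg's theorem that we need. In Section \ref{sec: mirrors}, we construct the mirrors. Section \ref{sec: cc} contains the proofs of Theorem \ref{thm: main} and Corollary \ref{cor: Anosov}, and Section \ref{sec: moduli} contains the proof of Theorem \ref{thm: surface}. The Appendix deduces the statement about infinitely generated reflection groups, Theorem \ref{thm: reflect}, from the finitely generated case.

\section{Invariant convex polyhedra}\label{sec: poly}

In this section, we set up the polyhedra that will serve as fundamental domains for reflection groups. They usually have infinitely many faces.

\subsection{$\Gamma$-polyhedra}
Let $\Sph^3$ be the sphere of rays in $\R^4$. We identify a subset of $\Sph^3$ with the cone over it, and often denote a vector and its ray by the same letter. Throughout Sections \ref{sec: poly} and \ref{sec: mirrors}, $\Omega\subset\Sph^3$ is a non-empty open set whose cone is convex and does not contain $0$. We do not assume that $\Omega$ is properly convex. Also, $\Gamma\subset\SL^\pm(4,\R)$ is a group that preserves $\Omega$ and acts properly discontinuously on it.

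A \emph{face}, \emph{edge} or \emph{vertex} of a convex set is an intersection with a supporting plane that has dimension $2$, $1$ or $0$ respectively.

\begin{definition}
A \emph{$\Gamma$-polyhedron} is a $\Gamma$-invariant convex set $P\subset\Omega$ that is closed in $\Omega$, has non-empty interior, and satisfies the following.
\begin{enumerate}
\item Near every point of $\Omega$, the set $P$ agrees with a finite intersection of closed half-spaces.
\item Every edge is compact, and there are finitely many $\Gamma$-orbits of faces and edges.
\item The closure of every face in $\Sph^3$ is properly convex, and has at most one point outside $\Omega$.
\end{enumerate}
We say that $P$ is \emph{simple} if every vertex lies on exactly three faces.
\end{definition}

Non-compact faces are only needed for punctured surfaces. Denote the faces of $P$ by $F_i$ for $i\in I$, and write $i\sim j$ if $F_i$ and $F_j$ are \emph{adjacent}, i.e.\ they are distinct and share an edge. A \emph{defining form} for $F_i$ is a non-zero linear form $\alpha_i$ that vanishes on $F_i$ and is non-positive on $P$. Then $P=\{x\in\Omega:\alpha_i(x)\le0\text{ for all }i\}$, and
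\begin{equation}\label{eqn: face}
\overline{F_i}=\{z\in\Sph^3:\alpha_i(z)=0,\ \alpha_j(z)\le 0\text{ for all }j\sim i\}.
\end{equation}
Indeed, suppose that $\alpha_i(z)=0$ and $z\notin\overline{F_i}$. By (3), the segment from a generic point of $F_i$ to $z$ leaves $\overline{F_i}$ through an edge $F_i\cap F_j$, so $\alpha_j(z)>0$.

\begin{remark}\label{rem: equivariant}
The stabilizer of a vertex, an edge or a compact face is finite. By averaging over these stabilizers, we may and will make all choices of vectors and forms $\Gamma$-equivariantly. There are finitely many orbits of edges, so any condition on the cells that meet an edge has to be checked in only finitely many cases.
\end{remark}

\subsection{Truncation}
The next lemma describes when a family of cuts has the expected combinatorial effect.

\begin{lem}\label{lem: trunc}
Let $P$ be a $\Gamma$-polyhedron. Let $\Zmc$ be a $\Gamma$-invariant set of pairwise disjoint vertices and edges of $P$, where both endpoints of every edge in $\Zmc$ lie on exactly three faces. Let $(\alpha_Z)_{Z\in\Zmc}$ be an equivariant family of linear forms with $\alpha_Z>0$ on $Z$. Suppose that
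\begin{itemize}
\item[$(*)$] every edge $e\notin\Zmc$ contains a point $p_e$ so that $\alpha_Z(p_e)<0$ for all $Z\in\Zmc$ that meet $e$.
\end{itemize}
Then the \emph{cap} $P\cap\{\alpha_Z\ge0\}$ is the convex hull of $Z$ and the zeros of $\alpha_Z$ on the edges outside $\Zmc$ that meet $Z$. Distinct caps are disjoint.
\end{lem}

\begin{proof}
By $(*)$, the form $\alpha_Z$ has a unique zero in the interior of each edge $e\notin\Zmc$ that meets $Z$. Call these zeros $z_1,\dots,z_k$.

If $Z$ is a vertex $v$, then $P$ lies in its tangent cone at $v$. So every $x\in P$ can be written as $cv+\sum c_jz_j$ with $c\in\R$ and $c_j\ge0$. If $\alpha_Z(x)\ge0$, then $c\ge0$, as required.

If $Z$ is an edge, then the defining forms of the four faces that meet $Z$ are linearly independent. They cut out a tetrahedron $T\supset P$ that has $Z$ as an edge. The points $z_1,\dots,z_4$ lie in the interiors of the four edges of $T$ that meet $Z$. Thus $T\cap\{\alpha_Z\ge0\}$ is the convex hull of $Z$ and these points. This hull lies in $P$, so it is the cap.

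Now let $Z'\ne Z$. By the above, $\alpha_{Z'}$ is negative at every vertex of $P$ outside $Z'$. It is therefore negative on $Z$, and on every edge disjoint from $Z'$. If $z_j$ lies on an edge $e$ that meets $Z'$, then $z_j$ lies between $Z$ and $p_e$, so again $\alpha_{Z'}(z_j)<0$. Hence $\alpha_{Z'}$ is negative on the cap of $Z$.
\end{proof}

The caps are compact and fall into finitely many orbits, so they are locally finite in $\Omega$. It follows that $P\cap\bigcap_Z\{\alpha_Z\le0\}$ is a $\Gamma$-polyhedron, which we call a \emph{truncation} of $P$ along $\Zmc$. It has one new face for each $Z$, with vertices $z_1,\dots,z_k$. We index this face by $Z$. Every face of $P$ and every edge outside $\Zmc$ survives, and every new vertex lies on exactly three faces.

\begin{remark}\label{rem: small}
Let $\beta_Z$ be the sum of the defining forms of the faces that contain $Z$, and let $\phi_Z$ be a form that is positive on $Z$, both chosen equivariantly. Since $\beta_Z<0$ on $P\setminus Z$, the forms $\alpha_Z=\beta_Z+\epsilon\phi_Z$ satisfy $(*)$ for small $\epsilon>0$. As $\epsilon\to0$, the cap of $Z$ shrinks to $Z$. So arbitrarily small truncations along $\Zmc$ always exist.
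\end{remark}

\subsection{Poles}

\begin{definition}
A \emph{polarization} of a $\Gamma$-polyhedron is an equivariant choice, for each face $F_i$, of a defining form $\alpha_i$ and a vector $b_i\in\overline\Omega$ with $\alpha_i(b_i)=2$. We call $b_i$ the \emph{pole} of $F_i$, and set
\[A_{ij}:=\alpha_i(b_j),\qquad r_i(x):=x-\alpha_i(x)b_i.\]
\end{definition}

The map $r_i$ is a reflection that fixes $F_i$ pointwise. If $A_{ij}=A_{ji}=0$, then $r_ir_j$ has order $2$. If $A_{ij}A_{ji}=2$, then $r_ir_j$ has order $4$. The following lemma, which is due to Vinberg \cite{Vi} for polytopes, shows that only adjacent faces need to be controlled.

\begin{lem}\label{lem: pairs}
Suppose that $A_{ij}\le0$ whenever $i\sim j$. If $F_i$ and $F_k$ are distinct and not adjacent, then $A_{ki}<0$ and $A_{ik}A_{ki}\ge4$.
\end{lem}

\begin{proof}
Let $x$ be a vector with $\alpha_i(x)\le0$ and $\alpha_j(x)\le0$ for all $j\sim i$. Then $z:=x-\frac12\alpha_i(x)b_i$ satisfies $\alpha_i(z)=0$ and $\alpha_j(z)\le0$ for all $j\sim i$. By \eqref{eqn: face}, we have $\alpha_k(z)\le0$, which means that
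\[2\alpha_k(x)\le\alpha_i(x)A_{ki}.\]
Taking $x$ in the relative interior of $F_k$ gives $A_{ki}\le0$. Thus all off-diagonal entries of $A$ are non-positive. We may therefore take $x=b_k$, which gives $4\le A_{ik}A_{ki}$.
\end{proof}

\subsection{Mirrored polyhedra}

\begin{definition}\label{def: mirrored}
A simple polarized $\Gamma$-polyhedron is \emph{mirrored} if its faces are given $\Gamma$-invariant colors in $\{0,1,2,3\}$ so that the following hold.
\begin{enumerate}
\item Adjacent faces have different colors, and every vertex lies on a face of color $3$.
\item Let $i\sim j$. If $F_i$ or $F_j$ has color $3$, then $A_{ij}=A_{ji}=0$. Otherwise, $A_{ij},A_{ji}<0$ and $A_{ij}A_{ji}=2$.
\item Any two common neighbors of two distinct faces of color $3$ are adjacent.
\end{enumerate}
\end{definition}

For $i\sim j$, set $m_{ij}=2$ in the first case of (2), and $m_{ij}=4$ in the second. For all other $i\ne j$, set $m_{ij}=\infty$.

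\begin{thm}\label{thm: reflect}
Let $P$ be a mirrored $\Gamma$-polyhedron. Let $W$ be the group generated by the $r_i$, let $\Gamma'$ be the group generated by $W$ and $\Gamma$, and let $\Omega':=W\cdot P$.
\begin{enumerate}
\item $W$ is the Coxeter group with exponents $m_{ij}$, and $\Gamma'=W\rtimes\Gamma$. The set $\Omega'$ is a convex open subset of $\Omega$ on which $\Gamma'$ acts properly discontinuously, and $\Omega'/\Gamma'=P/\Gamma$.
\item If $\Gamma$ is torsion-free, then it lies in a torsion-free subgroup $\Gamma''\subset\Gamma'$ of index at most $32$. The manifold $M=\Omega'/\Gamma''$ is a union of embedded copies of $P/\Gamma$, glued by a rule that depends only on the colors. If $\Gamma\subset\SL(4,\R)$, then $M$ is orientable.
\item Suppose that $\Gamma\subset\SL(4,\R)$ is torsion-free and word hyperbolic, that $P/\Gamma$ and all faces of $P$ are compact, and that $\Omega'$ is properly convex. Then $M$ admits a hyperbolic metric, and $\Omega'$ is strictly convex.
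\end{enumerate}
\end{thm}

We prove Theorem \ref{thm: reflect} in the Appendix.

\section{Constructing the mirrors}\label{sec: mirrors}

This section is devoted to the following theorem. Its hypothesis consists only of inequalities, which we will arrange later by placing each pole close to its face.

\begin{thm}\label{thm: mirrors}
Let $P$ be a simple polarized $\Gamma$-polyhedron so that $A_{FG}<-2$ for all adjacent faces $F,G$. Let $(U_F)$ be an equivariant family of convex open subsets of $\Sph^3$ with $F\cup\{b_F\}\subset U_F$. Then there are $\Gamma$-polyhedra $P\supset P_1\supset P_2\supset P_3$ so that
\begin{itemize}
\item $P_1$ is a truncation of $P$ along all of its vertices,
\item $P_2$ is a truncation of $P_1$ along the edges that come from edges of $P$,
\item $P_3$ is a truncation of $P_2$ along all of its vertices,
\end{itemize}
and $P\setminus P_3\subset\bigcup_FU_F$. Give colors $0$, $1$, $2$ to the faces of $P_3$ that come from vertices, edges, faces of $P$ respectively, and color $3$ to the others. Then the polarization of $P$ extends to one for which $P_3$ is mirrored.
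\end{thm}

The construction depends on one parameter $\epsilon>0$. All limits below are taken as $\epsilon\to0$. Using Remark \ref{rem: equivariant}, we fix $\epsilon$ at the end so that the finitely many smallness requirements hold.

\subsection{The polyhedron $P_1$}\label{sec: P1}
Represent the vertices of $P$ by vectors. Let $u$ be a vertex, and let $F,G,H$ be the faces that contain it. Choose a form $\phi_u$ with $\phi_u(u)=1$, and set
\[\beta_u:=\alpha_F+\alpha_G+\alpha_H,\qquad\alpha_u:=\beta_u+\epsilon\phi_u.\]
By Remark \ref{rem: small}, these forms define a truncation $P_1$, and the cap of $u$ lies in $U_F\cap U_G\cap U_H$ for small $\epsilon$.

Since $\beta_u(b_F)=2+A_{GF}+A_{HF}<0$, the number $A_{uF}=\alpha_u(b_F)$ has a negative limit. So do $A_{uG}$ and $A_{uH}$. The forms $\alpha_F,\alpha_G,\alpha_H,\alpha_u$ are a basis of $(\R^4)^*$, so we can define $b_u$ by
\begin{equation}\label{eqn: bu}
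\alpha_u(b_u)=2,\qquad\alpha_j(b_u)=\frac{2}{A_{uj}}\quad\text{for }j=F,G,H.
\end{equation}
Then $A_{uj}A_{ju}=2$, and $A_{ju}$ also has a finite negative limit.

\begin{lem}\label{lem: vertex}
The ray of $b_u$ converges to $u$. If $v\ne u$ is a vertex of $P$, then $A_{vu}\to-\infty$.
\end{lem}

\begin{proof}
The values of $\alpha_F,\alpha_G,\alpha_H$ at $b_u$ are bounded, while $\epsilon\phi_u(b_u)=2-\beta_u(b_u)$ converges to some $c>2$. Hence $\epsilon b_u\to cu$, and $\epsilon A_{vu}\to c\beta_v(u)<0$.
\end{proof}

\subsection{The polyhedron $P_2$}\label{sec: P2}
Let $e=F\cap G$ be an edge of $P$ with endpoints $u$ and $v$. The face that replaces $e$ will have the four neighbors $F,G,u,v$. Their defining forms are a basis for small $\epsilon$, because they converge to the basis $\alpha_F,\alpha_G,\beta_u,\beta_v$. For $t\ge0$, define
\[\alpha^t:=\alpha_F+\alpha_G-t(\alpha_u+\alpha_v),\qquad s_j(t):=-\alpha^t(b_j)\quad\text{for }j=F,G,u,v.\]
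When these four numbers are positive, define a vector $b^t$ by
\begin{equation}\label{eqn: be}
\alpha_j(b^t)=-\frac{2}{s_j(t)}\quad\text{for }j=F,G,u,v.
\end{equation}
Then $\alpha^t(b_j)$ and $\alpha_j(b^t)$ are negative and have product $2$. The one remaining equation is $\alpha^t(b^t)=2$.

\begin{prop}\label{prop: edge}
For small $\epsilon$, there is some $t_e>0$ at which all four $s_j$ are positive, and at which $t\mapsto\alpha^t(b^t)-2$ vanishes and changes sign. Furthermore, $t_e\to0$, and every limit point of the ray of $b^{t_e}$ lies in $e$.
\end{prop}

\begin{proof}
We compute that
\begin{align*}
s_F(t)&=-2-A_{GF}+t(A_{uF}+A_{vF}),\\
s_u(t)&=-A_{Fu}-A_{Gu}+t(2+A_{vu}),
\end{align*}
and similarly for $s_G$ and $s_v$. The constant terms of $s_u$ and $s_v$ are positive and bounded. By Lemma \ref{lem: vertex}, their slopes tend to $-\infty$. So if $t_*$ is the first positive zero of $s_us_v$, then $t_*\to0$.

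On the other hand, $s_F$ and $s_G$ have bounded slopes. Their constant terms do not depend on $\epsilon$, and are positive by the hypothesis of Theorem \ref{thm: mirrors}. Thus $s_F$ and $s_G$ are bounded below on $[0,t_*]$ by a positive constant that is independent of small $\epsilon$.

For $0\le t<t_*$, we have
\begin{equation}\label{eqn: depth}
\alpha^t(b^t)=-\frac{2}{s_F(t)}-\frac{2}{s_G(t)}+t\left(\frac{2}{s_u(t)}+\frac{2}{s_v(t)}\right).
\end{equation}
This rational function is negative at $t=0$, and tends to $+\infty$ as $t\to t_*$. Let $t_e$ be the first point where it crosses the value $2$. Then $0<t_e<t_*$, so $t_e\to0$.

The values of $\alpha_F$ and $\alpha_G$ at $b^{t_e}$ are bounded. The values of $\alpha_u$ and $\alpha_v$ are negative, and by \eqref{eqn: depth} their sum is less than $-2/t_e$. Hence $b^{t_e}$ goes to infinity, and every limit of its ray satisfies $\alpha_F=\alpha_G=0$ and $\beta_u,\beta_v\le0$. These conditions define $e$.
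\end{proof}

Set $\alpha_e:=\alpha^{t_e}$ and $b_e:=b^{t_e}$. These are unchanged if we exchange $F$ with $G$, or $u$ with $v$, so they are equivariant. Also, $\alpha_e$ is positive on $e\cap P_1$.

To verify $(*)$, we use the following projection. Suppose that $A_{ij},A_{ji}<0$ and $A_{ij}A_{ji}=2$. Then the matrix
\[B:=\begin{pmatrix}2&A_{ij}\\A_{ji}&2\end{pmatrix}\]
has determinant $2$. All entries of $B^{-1}$ are positive, and its diagonal entries are $1$. The projection onto $\{\alpha_i=\alpha_j=0\}$ along the span of $b_i$ and $b_j$ is
\begin{equation}\label{eqn: proj}
\pi_{ij}(x)=x+ab_i+a'b_j,\quad\text{where}\quad\begin{pmatrix}a\\a'\end{pmatrix}=-B^{-1}\begin{pmatrix}\alpha_i(x)\\\alpha_j(x)\end{pmatrix}.
\end{equation}
In particular, $a,a'>0$ if $\alpha_i(x),\alpha_j(x)<0$.

\begin{lem}
For small $\epsilon$, the forms $\alpha_e$ satisfy condition $(*)$ for $P_1$.
\end{lem}

\begin{proof}
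An edge of $P_1$ that is not being truncated has the form
\[\{\alpha_F=\alpha_u=0,\ \alpha_G\le0,\ \alpha_H\le0\},\]
where $F,G,H$ are the faces of $P$ at $u$. The truncated edges that meet it come from $e=F\cap G$ and $e'=F\cap H$. Fix $x$ in the interior of $P$. Since $\alpha_u\to\beta_u$, $\alpha_e\to\alpha_F+\alpha_G$ and $\alpha_{e'}\to\alpha_F+\alpha_H$, these three forms are negative at $x$ for small $\epsilon$. Each of $\alpha_G,\alpha_H,\alpha_e,\alpha_{e'}$ is then negative at $x$, at $b_F$ and at $b_u$. By \eqref{eqn: proj}, each is negative at $\pi_{Fu}(x)$, which is the required point.
\end{proof}

Lemma \ref{lem: trunc} now gives the simple polarized $\Gamma$-polyhedron $P_2$. Each of its vertices lies on three faces $u,e,F$ with $u\in e\subset F$. By construction,
\begin{equation}\label{eqn: P2}
A_{ij}<0\quad\text{and}\quad A_{ij}A_{ji}=2\quad\text{for all adjacent faces $i,j$ of $P_2$.}
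\end{equation}
By Lemma \ref{lem: vertex} and Proposition \ref{prop: edge}, we may assume that $b_u,b_e\in U_F\cap\Omega$ whenever $u\in e\subset F$. The cap of $e$ also lies in $U_F$, because its six vertices lie in the caps of the two endpoints of $e$. We now fix $\epsilon$.

\subsection{The polyhedron $P_3$}\label{sec: P3}
Let $\tau$ be a vertex of $P_2$, represented by a vector, and let $i,j,k$ be the faces that contain it. By \eqref{eqn: P2}, the corresponding $3\times3$ submatrix of $A$ has determinant
\[-4+A_{ij}A_{jk}A_{ki}+A_{ji}A_{kj}A_{ik}<0.\]
It follows that $b_i,b_j,b_k,\tau$ is a basis of $\R^4$. Define $b_\tau$ and $\alpha_\tau$ by
\begin{equation}\label{eqn: tau}
b_\tau:=\tau,\qquad\alpha_\tau(b_\tau)=2,\qquad\alpha_\tau(b_i)=\alpha_\tau(b_j)=\alpha_\tau(b_k)=0.
\end{equation}

\begin{lem}\label{lem: last}
The forms $\alpha_\tau$ satisfy condition $(*)$ for $P_2$. The zero of $\alpha_\tau$ on the edge between the faces $i$ and $j$ is $\pi_{ij}(b_k)$.
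\end{lem}

\begin{proof}
Let $\tau'$ be the other endpoint of this edge, and let $l\ne k$ be the third face at $\tau'$. Consider the matrices with positive entries
\[X:=-\begin{pmatrix}A_{ki}&A_{kj}\\A_{li}&A_{lj}\end{pmatrix},\quad Y:=-\begin{pmatrix}A_{ik}&A_{il}\\A_{jk}&A_{jl}\end{pmatrix},\quad\begin{pmatrix}n_{kk}&n_{kl}\\n_{lk}&n_{ll}\end{pmatrix}:=XB^{-1}Y.\]
Set $\xi:=A_{ki}A_{lj}$ and $\eta:=A_{kj}A_{li}$. By \eqref{eqn: P2},
\[\det X\det Y=(\xi-\eta)\left(\frac4\xi-\frac4\eta\right)\le0,\]
so $n_{kl}n_{lk}\ge n_{kk}n_{ll}$. Also, $n_{kk}>A_{ki}A_{ik}+A_{kj}A_{jk}=4$, and likewise $n_{ll}>4$.

Use $(-\alpha_k,-\alpha_l)$ as coordinates on the plane $\{\alpha_i=\alpha_j=0\}$. Then the edge is the positive quadrant, $\tau$ is the ray of $(0,1)$, and $\tau'$ is the ray of $(1,0)$. By \eqref{eqn: proj},
\[\pi_{ij}(b_k)=(n_{kk}-2,\ n_{lk}-A_{lk}),\qquad\pi_{ij}(b_l)=(n_{kl}-A_{kl},\ n_{ll}-2).\]
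Lemma \ref{lem: pairs}, applied to $P_2$, gives $A_{kl},A_{lk}\le0$. So both points lie in the interior of the edge, and
\[(n_{lk}-A_{lk})(n_{kl}-A_{kl})\ge n_{kk}n_{ll}>(n_{kk}-2)(n_{ll}-2).\]
This says that $\tau,\pi_{ij}(b_k),\pi_{ij}(b_l),\tau'$ are distinct and lie along the edge in this order. The form $\alpha_\tau$ is positive at the first of these points and vanishes at the second. The form $\alpha_{\tau'}$ is positive at the fourth and vanishes at the third. Hence both are negative between the second and the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: mirrors}]
Let $P_3$ be the truncation of $P_2$ given by Lemmas \ref{lem: trunc} and \ref{lem: last}. Suppose that $\tau$ lies on the faces $u,e,F$. Its cap is the convex hull of $\tau\in F$ and three positive combinations of $b_u,b_e,b_F$, so it lies in $U_F$. Thus all caps from the three rounds lie in $\bigcup_F U_F$.

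Condition (1) of Definition \ref{def: mirrored} is clear, and (2) follows from \eqref{eqn: P2} and \eqref{eqn: tau}. For (3), consider two common neighbors of the faces $\tau\ne\tau'$. The corresponding faces of $P_2$ both contain the segment from $\tau$ to $\tau'$. So they share an edge, and this edge survives in $P_3$.
\end{proof}

\section{Cocompact extensions of convex cocompact groups}\label{sec: cc}

We now prove Theorem \ref{thm: main}. In this section, $\Omega$ is properly convex. We lift it to $\Sph^3$, and lift $\Gamma$ to the subgroup of $\SL^\pm(4,\R)$ that preserves the lifted domain. The following is the definition from \cite{DGK}, in the form given in \cite[Definition 1.1]{DGKLM}.

\begin{definition}\label{def: cc}
A discrete group $\Gamma$ acts \emph{convex cocompactly} on $\Omega$ if it acts cocompactly on a non-empty closed convex subset $D\subset\Omega$ whose closure contains all accumulation points of all $\Gamma$-orbits in $\Omega$.
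\end{definition}

Recall that the Hilbert metric $d_\Omega$ is proper, that it dominates a multiple of the Euclidean metric in an affine chart containing $\overline\Omega$, and that metric neighborhoods of convex sets are convex \cite[\S18]{Bu}. In particular, we may replace $D$ by a closed neighborhood, and so assume that $K\subset D$.

\subsection{A polyhedral neighborhood of $D$}

\begin{prop}\label{prop: nbhd}
There is a simple $\Gamma$-polyhedron $P$ with compact faces so that $P/\Gamma$ is compact and $D$ lies in the interior of $P$.
\end{prop}

\begin{proof}
Let $D_1$ be the closed $1$-neighborhood of $D$. It is convex, and $D_1/\Gamma$ is compact. Every $z\in\overline{D_1}\setminus\Omega$ is a limit of points $\gamma_mx_m$, where $\gamma_m\in\Gamma$ and $x_m\to x\in D_1$. Since $d_\Omega(\gamma_mx_m,\gamma_mx)\to0$, we also have $\gamma_mx\to z$. Thus
\begin{equation}\label{eqn: ideal}
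\overline{D_1}\setminus\Omega\subset\overline D.
\end{equation}

Let $\Sigma$ be the frontier of $D_1$ in $\Omega$. For each $x\in\Sigma$, there is a linear form $\alpha$ that is positive at $x$ and negative on $\overline D$. By \eqref{eqn: ideal}, the set $D_1\cap\{\alpha\ge0\}$ is compact. Since $\Sigma/\Gamma$ is compact, we can choose finitely many $\Gamma$-orbits of such forms so that at each point of $\Sigma$ one of them is positive. The corresponding compact sets are locally finite in $\Omega$.

Let $P_0$ be the set of points in $D_1$ where all the chosen forms are non-positive. It contains a neighborhood of $D$. It avoids $\Sigma$, so locally it is a finite intersection of half-spaces. Each of its faces lies in one of the compact sets above. By cocompactness, there are finitely many orbits of faces and edges, so $P_0$ is a $\Gamma$-polyhedron. Let $P$ be a small truncation of $P_0$ along all of its vertices.
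\end{proof}

\subsection{The extension}

\begin{proof}[Proof of (1), (2) and (3) of Theorem \ref{thm: main}]
Let $P$ be as in Proposition \ref{prop: nbhd}. (If $P$ has no faces, then $P=\Omega$ and $W$ is trivial.) Choose $\delta>0$ so that the open $\delta$-neighborhood $U_F$ of every face $F$ is disjoint from $D$. Equivariantly, choose a defining form $\alpha_F$, a vector $x_F$ in the relative interior of $F$, and a vector $y_F$ with $\alpha_F(y_F)=2$. Set
\[b_F:=y_F+Rx_F.\]
If $G$ is adjacent to $F$, then $\alpha_G(x_F)<0$. So for large $R$, we have $A_{GF}<-2$ for all adjacent faces, and $b_F\in U_F$ for all $F$.

Theorem \ref{thm: mirrors} gives a mirrored $\Gamma$-polyhedron $P_3$. It has compact quotient, and it contains $D$ in its interior because the caps are closed, locally finite and disjoint from $D$. Apply Theorem \ref{thm: reflect} to $P_3$. The domain $\Omega'\subset\Omega$ is properly convex, so $\Gamma'$ embeds in $\PGL(4,\R)$. This proves (1) and (3).

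For (2), note that $\Gamma$ is finitely generated. By Selberg's lemma, it has a torsion-free subgroup of finite index that lies in $\SL(4,\R)$. Replacing $\Gamma$ by this subgroup changes neither $W$ nor $\Omega'$, and then (3) of Theorem \ref{thm: reflect} applies.
\end{proof}

\begin{proof}[Proof of (4) of Theorem \ref{thm: main}]
Since $\Gamma$ is finitely presented, a representation close to the inclusion lifts to a representation $\rho:\Gamma\to\SL^\pm(4,\R)$ close to the inclusion. The group $\Gamma$ acts freely on the set of faces of $P_3$. Keep $\alpha_F$, $b_F$ and $\alpha_u$ unchanged for one $F$ and one $u$ in each orbit, and extend these choices $\rho$-equivariantly.

Now repeat the algebraic steps of Section \ref{sec: mirrors}. The equations \eqref{eqn: bu} determine the new $b_u$. Because of the sign change in Proposition \ref{prop: edge}, the new equation $\alpha^t(b^t)=2$ has a solution near $t_e$, and this determines $\alpha_e$ and $b_e$. Finally, choose $b_\tau$ near its old value in the common kernel of the three adjacent forms, and define $\alpha_\tau$ by \eqref{eqn: tau}. Only finitely many orbits are involved.

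The new data is $\rho$-equivariant and satisfies the equations in (2) of Definition \ref{def: mirrored}. So the new reflections satisfy the Coxeter relations, and $\rho$ extends to $W\rtimes\Gamma$. The solutions can be chosen so that this extension converges to the inclusion as $\rho$ does. By Koszul's theorem \cite{Ko}, the holonomies of convex $\rp^3$ structures on the closed manifold $M$ form an open set of representations. This proves (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Anosov}]
By \cite[Theorem 1.15]{DGK}, an infinite discrete group is word hyperbolic and convex cocompact if and only if it is projective Anosov and preserves a properly convex domain. So the forward direction follows from (1) and (2) of Theorem \ref{thm: main}. Conversely, a group that divides a strictly convex domain is word hyperbolic and projective Anosov \cite{Be1}. A retract of such a group is finitely generated and undistorted, so it is also projective Anosov.
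\end{proof}

\section{The moduli space of convex $\rp^2$ structures via a single $3$-manifold}\label{sec: moduli}

In this section, we prove Theorem \ref{thm: surface}. The task is to thicken every $\mu\in\Cmc(S)^{\rm fin}$ to a polyhedron whose combinatorial type does not depend on $\mu$.

Let $C\subset\R^3$ be the open convex cone over the developing image of $\mu$, let $C^*$ be the open dual cone, and let $\Gamma\subset\SL(3,\R)$ be the holonomy group. Write the points of $\R^4=\R^3\oplus\R$ as $(v,t)$, let $\Gamma$ act trivially on the last coordinate, and set $\iota(v,t):=(v,-t)$. Then $\widehat\Gamma:=\Gamma\times\langle\iota\rangle$ acts properly discontinuously on
\[\Omega:=C\times\R\subset\Sph^3.\]

\subsection{The initial polyhedron}
We first choose a $\Gamma$-invariant, closed, discrete set $\Bmc\subset\overline{C^*}\setminus\{0\}$ of linear forms. If $S$ is closed, let $\Bmc$ be any orbit in $C^*$. It is closed and discrete in $(\R^3)^*$, since $\Gamma$ acts properly on $C^*$ and preserves the level sets of the characteristic function of $C^*$, which are closed in $(\R^3)^*$.

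Suppose that $S$ has punctures. By Marquis \cite{Ma12}, both $\mu$ and its dual are strictly convex and have finite area, and every peripheral element is unipotent with a single Jordan block. Let $\Bmc$ be a $\Gamma$-invariant set that consists of one form on each ray in $\partial C^*$ that is fixed by a peripheral element. We use the following facts from Cooper--Long's extension of the Epstein--Penner construction \cite{CoL}, applied to the dual of $\mu$.
\begin{itemize}
\item $\Bmc$ is closed and discrete in $(\R^3)^*$.
\item The part of the boundary of the closed convex hull of $\Bmc$ that lies in $C^*$ is tiled by polygons with vertices in $\Bmc$. These project to a finite ideal cell decomposition of the dual surface.
\item For each such polygon $\sigma$, there is some $v_\sigma\in C$ so that $f(v_\sigma)\ge1$ for all $f\in\Bmc$, with equality at the vertices of $\sigma$.
\end{itemize}

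Let $f\in\Bmc$, and let $\gamma$ generate its stabilizer. Choose $v_0$ with $f(v_0)=1$, and set $L:=\log\gamma$. Write the points of the affine plane $\{f=1\}$ as $v_0+xLv_0+yL^2v_0$. In these coordinates,
\begin{equation}\label{eqn: parabolic}
\gamma(x,y)=\left(x+1,\ y+x+\tfrac12\right).
\end{equation}
The vector $p_f:=L^2v_0$ is fixed by $\gamma$ and depends only on $f$.

In both cases, define
\[h(v):=\min_{f\in\Bmc}f(v),\quad V_f:=\{v\in C:f(v)=h(v)\},\quad P_\mu:=\{(v,t)\in\Omega:|t|\le h(v)\}.\]

\begin{lem}\label{lem: initial}
The set $P_\mu$ is a $\widehat\Gamma$-polyhedron, and its faces are the graphs of $\pm f$ over $V_f$ for $f\in\Bmc$. If $S$ is closed, these are compact. Otherwise, $V_f\cap\{f=1\}=\{y\ge k(x)\}$, where $k$ is convex and piecewise linear, and $k(x)-x^2/2$ is periodic.
\end{lem}

\begin{proof}
Given a compact subset of the cone $C$ and a constant, only finitely many $f\in\Bmc$ fall below that constant somewhere on the subset. So $h$ is positive, and locally it is a minimum of finitely many forms. In particular, the $V_f$ are a locally finite family. If $S$ is closed, then $\Gamma$ permutes them simply transitively and acts cocompactly on the projectivization of $C$. Hence each $V_f$ projects to a compact polygon with non-empty interior.

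Suppose that $S$ has punctures. Let $V\subset\{f=1\}$ be the closed convex set where $f'\ge1$ for all $f'\in\Bmc$. It is non-empty, $\gamma$-invariant, and not the whole plane. By \eqref{eqn: parabolic}, it is the epigraph of a convex function $k:\R\to\R$ so that $k(x)-x^2/2$ has period $1$.

Let $\sigma_m$, for $m\in\Z$, be the consecutive polygons with vertex $f$. If $f'$ is the other endpoint of the side shared by $\sigma_m$ and $\sigma_{m+1}$, then $f'=1$ on the segment from $v_{\sigma_m}$ to $v_{\sigma_{m+1}}$. So this segment lies in the graph of $k$. The union of these segments is connected and $\gamma$-invariant, so it is the whole graph. Thus $k$ is piecewise linear, with finitely many pieces in each period. Since the graph lies in $C$, so does its convex hull $V$, and therefore $V=V_f\cap\{f=1\}$. Finally, $k$ grows quadratically. So the edges are compact, and the only point at infinity of either face over $V_f$ is $(p_f,0)$.
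\end{proof}

\subsection{A common combinatorial type}
Let $\overline S$ be the closed surface obtained by filling in the punctures. Let $P$ be a $\widehat\Gamma$-polyhedron obtained from $P_\mu$ by finitely many truncations whose caps avoid $\{t=0\}$. Then $P=\{|t|\le h_P(v)\}$ for some positive concave function $h_P$ on $C$. The faces of $P$ in $\{t>0\}$ project to a cell decomposition of $\overline S$, in which the punctures lie in distinct open $2$-cells. Let $\Tmc(P)$ be the dual cell decomposition, chosen so that the punctures are vertices.

Truncating $P$ along an orbit of vertices changes $\Tmc(P)$ by coning off the dual $2$-cell from a new interior vertex. Truncating along an orbit of edges, as in Lemma \ref{lem: trunc}, changes $\Tmc(P)$ by the stellar subdivision of the dual edge. We will use two facts about stellar subdivisions of finite simplicial complexes.
\begin{itemize}
\item Every subdivision of a complex is refined by an iterated stellar subdivision of that complex \cite[Chapter 1, Lemma 4]{Ze}.
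\item Any two linear triangulations of the same compact polyhedron in $\R^d$ have a common iterated stellar subdivision. This is due to Adiprasito--Pak \cite[Theorem 1.1]{AP}; see also Ewald \cite{Ew} for dimension two.
\end{itemize}

\begin{prop}\label{prop: type}
There is a triangulation $\Tmc$ of $\overline S$ with the following property. For every $\mu\in\Cmc(S)^{\rm fin}$, there is a simple polyhedron $P$ as above, and an orientation-preserving homeomorphism of $\overline S$ that preserves the punctures and sends $\Tmc$ to $\Tmc(P)$.
\end{prop}

\begin{proof}
The decomposition $\Tmc(P_\mu)$ has $m:=\max(1,n)$ vertices, and its $2$-cells have at least three sides. So it has at most $6g-6+3m$ edges. Using Remark \ref{rem: small}, truncate all vertices of $P_\mu$, and then all of its original edges. This replaces $\Tmc(P_\mu)$ by its barycentric subdivision. Doing so twice gives a simplicial triangulation whose size is bounded in terms of $g$ and $n$. Up to homeomorphisms as in the statement, there are only finitely many such triangulations $\Tmc_1,\dots,\Tmc_N$.

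Realize $\overline S$ as a polyhedron in some $\R^d$. Since piecewise linear structures on surfaces are unique, we may take each $\Tmc_a$ to be a piecewise linear triangulation of this polyhedron. By the first fact, $\Tmc_a$ has an iterated stellar subdivision that is linear in $\R^d$. By the second fact and induction, there is a common iterated stellar subdivision $\Tmc$ of $\Tmc_1,\dots,\Tmc_N$.

If $\Tmc(P)$ is simplicial, then $P$ is simple, and the edges of $P$ in any one orbit are pairwise disjoint. So by Remark \ref{rem: small}, every stellar subdivision of $\Tmc(P)$ is realized by a small truncation. Applying this repeatedly leads from $\Tmc_a$ to $\Tmc$.
\end{proof}

\subsection{The manifold $M$}

\begin{proof}[Proof of Theorem \ref{thm: surface}]
Given $\mu$, let $P$ be as in Proposition \ref{prop: type}. Each face $F$ in $\{t>0\}$ has a unique defining form $\alpha_F(v,t)=t-f_F(v)$. If $F$ is compact, choose $x_F$ equivariantly in its relative interior. Otherwise $f_F\in\Bmc$, and we set $x_F:=(p_{f_F},0)$.

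In both cases, $\alpha_G(x_F)<0$ for every $G$ adjacent to $F$. In the second case, this holds because $x_F\in\overline F$, and equality would force the edge $F\cap G$ to be non-compact. Define
\[b_F:=(0,2)+Rx_F,\qquad U_F:=\{t>0\},\]
and use $\iota$ to extend these choices to the faces in $\{t<0\}$. For large $R$, Theorem \ref{thm: mirrors} applies to the $\widehat\Gamma$-polyhedron $P$. It gives a mirrored polyhedron $P_3$ that contains $C\times\{0\}$ in its interior. Regard $P_3$ as a $\Gamma$-polyhedron, and let $\Omega'$ and $M=\Omega'/\Gamma''$ be given by Theorem \ref{thm: reflect}.

\emph{The domain $\Omega'$ is properly convex.} The largest linear subspace in the closure of the cone $\Omega'$ is $W$-invariant. Since $\Omega'\subset C\times\R$, it lies in the line $\{0\}\times\R$. This line is not $W$-invariant, because $r_F(0,1)=(0,-1)-Rx_F$. So the subspace is trivial.

\emph{The surface is totally geodesic.} Since $P_3\subset\Omega'\subset\Omega$, we have $\Omega'\cap\{t=0\}=C\times\{0\}$. The quotient of this set by $\Gamma$ is $S$ with the structure $\mu$. It is properly embedded in $P_3/\Gamma$, and hence in $M$.

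\emph{The pair $(M,S)$ does not depend on $\mu$.} Rescaling $t$ by $h_{P_3}$ identifies $P_3/\Gamma$ with $S\times[-1,1]$. Both boundary components carry the same colored cell decomposition, which is obtained from $\Tmc(P)$ by the combinatorial rule in Theorem \ref{thm: mirrors}. By Proposition \ref{prop: type}, a map $\varphi\times\mathrm{id}$ carries one fixed colored model to this one, where $\varphi$ is an orientation-preserving homeomorphism of $S$. By (2) of Theorem \ref{thm: reflect}, we obtain a homeomorphism from a fixed pair to $(M,S)$ that restricts to $\varphi$ on $S$. In dimension three, we may replace it by an isotopic diffeomorphism of pairs. The structure induced on the fixed surface is then in the $\MCG(S)$-orbit of $\mu$.

If $S$ is closed, then $P_3/\Gamma$ is compact, and (3) of Theorem \ref{thm: reflect} finishes the proof.

\emph{The volume is finite when $S$ has punctures.} There are $n$ orbits in $\Bmc$. So it suffices to show, for each $f\in\Bmc$ with stabilizer $\langle\gamma\rangle$, that the part of $P_3$ over $V_f$ has finite volume modulo $\langle\gamma\rangle$. Use the coordinates $(x,y,t)$ on the affine chart $\{f=1\}$. The reflections in the two non-compact faces over $V_f$ are
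\[r_\pm(x,y,t)=\big(x,\ y-R(\pm t-1),\ \pm2-t\big).\]
Both of them, and also $\gamma$, preserve the function
\[q:=y-\frac{x^2}{2}-\frac{Rt^2}{4}.\]

The caps removed in passing from $P_\mu$ to $P_3$ fall into finitely many $\Gamma$-orbits, and each lies over finitely many of the regions $V_{f'}$. So modulo $\langle\gamma\rangle$, only finitely many of them meet $V_f\times\R$. By Lemma \ref{lem: initial}, the set $E_c:=\{q>c,\ |t|\le1\}$ therefore lies in $P_3\cap(V_f\times\R)$ for large $c$. The complement of $E_{c+1}$ in $P_3\cap(V_f\times\R)$ is compact modulo $\langle\gamma\rangle$.

Applying $\langle r_+,r_-\rangle$ to $E_c$, we see that $\Omega'$ contains $\{q>c\}$. This set is projectively an ellipsoid, so its Hilbert metric is hyperbolic. The subset $\{q>c+1\}$ is a horoball, and $\langle\gamma,r_+,r_-\rangle$ acts cocompactly on its boundary horosphere. Thus $E_{c+1}/\langle\gamma\rangle$ has finite hyperbolic volume. Hilbert volume decreases when the ambient domain grows, so this set also has finite volume in $M$.
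\end{proof}

\begin{remark}
We do not claim that the structures on $M$ depend continuously on $\mu$ over the whole moduli space, or that they can be deformed to the hyperbolic structure on $M$. The method is also special to dimension three. In higher dimensions, three mirrors that generate an infinite group meet along a face of positive dimension, and the truncation in Section \ref{sec: P3} is no longer available.
\end{remark}

\appendix
\section{The Proof of Theorem \ref{thm: reflect}}

For $J\subset I$, let $W_J$ be the group generated by the $r_j$ with $j\in J$, and let $\Delta_J\subset\R^4$ be the cone where $\alpha_j\le0$ for all $j\in J$. Set $\Delta:=\Delta_I$, so that $P=\Delta\cap\Omega$. By Definition \ref{def: mirrored} and Lemma \ref{lem: pairs}, every finite $J$ satisfies the hypotheses of the following theorem \cite{Vi} (see also \cite[Section 3]{DGKLM}).

\begin{thm}[Tits, Vinberg]\label{thm: Vinberg}
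Suppose that $J$ is finite and that $\Delta_J$ has non-empty interior. For distinct $i,j\in J$, suppose that $A_{ij}$ and $A_{ji}$ are both negative or both zero, that $A_{ij}A_{ji}=4\cos^2(\pi/m_{ij})$ if $m_{ij}<\infty$, and that $A_{ij}A_{ji}\ge4$ if $m_{ij}=\infty$. Then the following hold.
\begin{enumerate}[(a)]
\item $W_J$ is the Coxeter group with exponents $m_{ij}$.
\item If $w\in W_J$, $i\in J$, and $r_iw$ is longer than $w$, then $\alpha_i\le0$ on $w\Delta_J$.
\item If $w\in W_J$ and $x,wx\in\Delta_J$, then $w$ is a product of generators $r_j$ with $\alpha_j(x)=0$.
\item $W_J\Delta_J$ is convex, and it is all of $\R^4$ if $W_J$ is finite.
\end{enumerate}
\end{thm}

Every element of $W$ involves only finitely many generators, so (a), (b) and (c) also hold for $J=I$.

\begin{proof}[Proof of (1) of Theorem \ref{thm: reflect}]
By (b) and induction on length,
\begin{equation}\label{eqn: positive}
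wx-x\in\sum_{j\in J}\R_{\ge0}\,b_j\quad\text{for all }x\in\Delta\text{ and }w\in W_J.
\end{equation}
The poles lie in $\overline\Omega$, so this implies that $\Omega'\subset\Omega$.

Next, we show that $W\Delta$ is convex. Any two of its points lie in $W_J\Delta$ for some finite $J$. By (d), a point $z$ between them satisfies $wz\in\Delta_J$ for some $w\in W_J$. For $k\notin J$, \eqref{eqn: positive} shows that $\alpha_k\le0$ on $W_J\Delta$. Since $wz$ lies between two points of $W_J\Delta$, we get $\alpha_k(wz)\le0$. So $wz\in\Delta$. As $\Omega'\subset\Omega$ is $W$-invariant and $P=\Delta\cap\Omega$, it follows that
\[\Omega'=W\Delta\cap\bigcap_{w\in W}w\Omega\]
is convex.

For $x\in P$, let $J(x)$ be the set of faces that contain $x$. By (1) and (2) of Definition \ref{def: mirrored}, the group $W_{J(x)}$ is finite. At a vertex, it is the product of $\Z/2\Z$ and a dihedral group of order $8$. Near $x$, the sets $P$ and $\Delta_{J(x)}$ agree. By (c) and (d), a small neighborhood of $x$ is covered by the translates $wP$ with $w\in W_{J(x)}$, and meets no other translate. So $\Omega'$ is open, and the translates of $P$ are locally finite in it.

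By equivariance, $\Gamma$ normalizes $W$. By (c), each $W$-orbit in $\Omega'$ meets $P$ exactly once, and no non-trivial element of $W$ preserves $P$. Hence $\Gamma'=W\rtimes\Gamma$ and $\Omega'/\Gamma'=P/\Gamma$. The action of $\Gamma'$ is properly discontinuous, because the tiling is locally finite and the stabilizer $\Gamma$ of $P$ acts properly discontinuously on $P$.
\end{proof}

\begin{proof}[Proof of (2) of Theorem \ref{thm: reflect}]
The three Pauli matrices are involutions of determinant $-1$. Their pairwise products have order $4$, and they generate a group $Q_0$ of order $16$. Define $\theta:\Gamma'\to Q_0\times\Z/2\Z$ by sending $\Gamma$ to the identity, the reflections of colors $0,1,2$ to the three Pauli matrices, and the reflections of color $3$ to the generator of $\Z/2\Z$. By (1), this is a homomorphism. Set $\Gamma'':=\ker\theta$.

Since $\Gamma$ acts freely on $\Omega$, (c) shows that the stabilizer of $x\in P$ in $\Gamma'$ is $W_{J(x)}$. The map $\theta$ is injective on this group. So $\Gamma''$ acts freely on the contractible manifold $\Omega'$, and is torsion-free.

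The quotient $M$ consists of one copy of $P/\Gamma$ for each $a\in\theta(\Gamma')$. The copies indexed by $a$ and $a\theta(r_i)$ are glued by the identity along the image of $F_i$. This rule depends only on the colors. Each copy is embedded, since the projection $M\to P/\Gamma$ restricts to the identity on it. Finally, an element of $W\cap\Gamma''$ has even length. So if $\Gamma\subset\SL(4,\R)$, then $\Gamma''\subset\SL(4,\R)$ and $M$ is orientable.
\end{proof}

The last statement needs one more lemma.

\begin{lem}\label{lem: Moussong}
For every finite $J\subset I$, the group $W_J$ is word hyperbolic.
\end{lem}

\begin{proof}
By Moussong's criterion \cite{Mo}, we have to exclude irreducible affine standard subgroups of rank at least $3$, and pairs of commuting infinite standard subgroups with disjoint generating sets.

Our finite exponents are $2$ and $4$, so the only possible affine subgroup is the $(4,4,2)$ triangle group. Each of its generators belongs to a pair with exponent $4$, so none has color $3$. But every pair with exponent $2$ contains a face of color $3$.

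Suppose that $J_1,J_2$ are disjoint and non-empty, and that $m_{ij}=2$ for all $i\in J_1$ and $j\in J_2$. Each such pair contains exactly one face of color $3$. So one of the two sets, say $J_1$, consists of faces of color $3$. If $W_{J_1}$ is infinite, then $|J_1|\ge2$. By (3) of Definition \ref{def: mirrored}, the faces in $J_2$ are then pairwise adjacent.

If $J_2$ contained three faces $j,k,l$, they would have colors $0,1,2$. As in Section \ref{sec: P3}, their $3\times3$ submatrix of $A$ would be invertible. So the common kernel of $\alpha_j,\alpha_k,\alpha_l$ would be a line, and it would contain the poles of any two faces $i\ne i'$ in $J_1$. Likewise, $\alpha_i$ and $\alpha_{i'}$ would both vanish on the three independent vectors $b_j,b_k,b_l$. Then the distinct faces $F_i$ and $F_{i'}$ would lie in the same plane, which is impossible. Hence $|J_2|\le2$, and $W_{J_2}$ is finite.
\end{proof}

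\begin{proof}[Proof of (3) of Theorem \ref{thm: reflect}]
Suppose for contradiction that $\Gamma'$ has a subgroup $H\cong\Z^2$. By Lemma \ref{lem: Moussong}, $W$ has no such subgroup, so the image of $H$ in $\Gamma$ is infinite. Since $\Gamma$ is word hyperbolic, $H\cap W$ is non-trivial. Choose a non-trivial $w\in H\cap W$, and an element of $H$ whose image $\gamma\in\Gamma$ has infinite order. These two elements commute, so $w$ is conjugate in $W$ to $\gamma^mw\gamma^{-m}$ for every $m$.

Choose a finite $J$ with $w\in W_J$. The faces are compact, so $\gamma^mJ\cap J=\emptyset$ for large $m$. Since all finite exponents are even, there is a retraction $W\to W_J$ that kills the generators outside $J$. It kills $\gamma^mw\gamma^{-m}\in W_{\gamma^mJ}$, and hence it kills $w$. This is a contradiction.

Thus $M$ is a closed, orientable, aspherical $3$-manifold whose fundamental group contains no $\Z^2$. By Perelman's geometrization theorem (see \cite{BBBMP}), $M$ admits a hyperbolic metric, so $\Gamma''$ is word hyperbolic. By Benoist \cite[Theorem 1.1]{Be1}, a properly convex domain that is divided by a word hyperbolic group is strictly convex.
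\end{proof}

\end{document}
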